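# Effective cycles on Shimura varieties mod $p$: a cone theorem in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the special fiber of a toroidally compactified Hodge-type Shimura variety at an odd prime of good reduction, or one of its flag spaces. We prove that, for intersection with tautological classes, every effective cycle on $X$ is a limit of effective *local* cycles. These are the cycles cut out by the universal $p$-divisible group; in particular they are Hecke-invariant. We also prove that, in every dimension, the resulting closed cone and the dual cone of nef tautological classes depend only on the adjoint zip datum $(G^{\rm ad},\mu^{\rm ad})$. For divisors, the theorem gives the Goldring–Koskivirta Cone Conjecture for these varieties, up to closure. In higher codimension it answers, again up to closure, the enlarged form of a question of Cooper–Goldring on strata-effectivity, and it settles the original form in new cases. The proof moves cycles on the Hodge–Tate flag variety, working modulo $p^N$.

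## 1. Introduction

On a flag variety, every effective cycle is rationally equivalent to an effective cycle stable under a Borel subgroup. The reason is that a connected solvable group can be used to degenerate it [Hi]. A mod $p$ Shimura variety has the tautological ring of a flag variety, but carries no such action. This paper shows that the conclusion nevertheless survives numerically, with Hecke correspondences in the role of the Borel subgroup.

### 1.1. Effective cones

Let $p>2$, $k=\overline{\mathbf F}_p$ and $O=W(k)$. Let $(\mathbf G,\mathbf X)$ be a Hodge-type Shimura datum, $\mathcal G$ a reductive $\mathbf Z_p$-model of $\mathbf G$, and $G$ its special fiber. Let $\mathscr X^\circ/O$ be the integral canonical model of level $\mathcal G(\mathbf Z_p)K^p$, with $K^p$ sufficiently small [Ki10]. Let $\mathscr X$ be a smooth projective toroidal compactification [MP], chosen as in [CG, §1.1]. Write $X^\circ\subset X$ for the special fibers. There is a smooth surjective zip period map $\zeta:X\to G\text{-}\mathtt{Zip}^\mu$ [GK19, And].

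Let $P$ be the Hodge parabolic, $L$ its Levi subgroup and $T\subset B\subset P$ a Borel pair. For $B\subset P_0\subset P$, let $X^{P_0}$ be the partial flag space. Thus $X^P=X$, and $Y:=X^B$ is the full flag space.

Let $\mathsf R^*$ be the rational Chow ring of $G\text{-}\mathtt{ZipFlag}^{\mu,P_0}$. It depends only on $(G^{\rm ad},\mu^{\rm ad},P_0)$. Pullback identifies it with the tautological ring $\mathsf T^*(X^{P_0})$, on which the intersection pairing is perfect ([WZ], [CG, §§3.1, 3.4]). Every $d$-cycle $Z$ on $X^{P_0}$, tautological or not, has a *tautological projection*
$$\tau(Z)\in\operatorname{Hom}(\mathsf R^d,\mathbf R),\qquad \tau(Z)(c)=\deg(c\cap Z).$$
The map $\tau$ is injective on tautological classes. Let $\mathsf{Eff}_d(X^{P_0})$ be the convex cone spanned by the $\tau(Z)$ with $Z$ effective. A class $c\in\mathsf R^d$ is *nef* if it is non-negative on this cone.

### 1.2. Earlier work

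**1.2.1. Divisors, d'après Goldring–Koskivirta.** The Cone Conjecture [GK18] predicts that the cone $\mathscr C_X$ of weights of mod $p$ automorphic forms equals the cone $\mathscr C_{G\text{-}\mathtt{Zip}^\mu}$. This is a statement about effective divisors on $Y$. It was proved for Hilbert modular varieties [GK18, DK], in several cases of small rank [GK22], and for all Siegel varieties by Koskivirta [Ko].

**1.2.2. Curves, d'après Yang.** The cone $\mathsf{Eff}_1$ is dual to the cone of nef automorphic line bundles. Yang [Ya] gives ampleness and nefness criteria for these bundles on unitary Shimura varieties.

**1.2.3. All codimensions, d'après Cooper–Goldring.** Cooper and Goldring ask whether effective tautological classes are *strata-effective*, that is, non-negative combinations of classes of zip (flag) strata closures [CG, §1.3]. They view this as the higher-codimensional form of the Cone Conjecture. They prove it for linear stratifications, for split Hilbert modular varieties and for certain generically ordinary curves. They disprove it on inert Hilbert modular threefolds [CG, §6.2], and they suggest enlarging the supply of "tautologically effective" classes.

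### 1.3. Local cycles

We make the enlargement by replacing the $p$-torsion with the whole $p$-divisible group. Let $A$ be the universal abelian scheme. For $x,x'\in X^\circ(k)$, an *isomorphism at $p$* is an isomorphism $A_x[p^\infty]\cong A_{x'}[p^\infty]$ respecting the crystalline tensors. The resulting equivalence classes of points are the *central leaves*. By Serre–Tate theory (2.2.1), an isomorphism at $p$ identifies the base changes of $X^{P_0}$ to $\widehat{\mathcal O}_{X,x}$ and to $\widehat{\mathcal O}_{X,x'}$.

**1.3.1. Definition.** A cycle with rational coefficients on $X^{P_0}$ is *local* if it is preserved by all these identifications and has no component over the boundary $X\setminus X^\circ$. Let $\mathsf{Eff}^{\rm loc}_d(X^{P_0})$ be the cone spanned by the projections of the effective local $d$-cycles.

Over $X^\circ$, a local cycle is invariant under all prime-to-$p$ Hecke correspondences, and the image of its support is a union of central leaves.

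### 1.4. The cone theorem

**1.4.1. Theorem.** *Let $X_1,X_2$ be as in §1.1, possibly equal, and fix an isomorphism $(G_1^{\rm ad},\mu_1^{\rm ad})\cong(G_2^{\rm ad},\mu_2^{\rm ad})$. For every $P_0$ and every effective $d$-cycle $Z$ on $X_1^{P_0}$, there are effective local $d$-cycles $Z_N$ on $X_2^{P_0}$ such that*
$$\lim_{N\to\infty}\tau(Z_N)=\tau(Z).$$

**1.4.2. Corollary.** *For all $X$, $P_0$ and $d$:*

(a) *The cones $\mathsf{Eff}_d(X^{P_0})$ and $\mathsf{Eff}^{\rm loc}_d(X^{P_0})$ have the same closure. Every rational point in its interior is the projection of an effective local cycle.*

(b) *A class in $\mathsf R^d$ is nef if and only if it is non-negative on all effective local $d$-cycles.*

(c) *The closed cone in (a) and the nef cone in $\mathsf R^d$ depend only on $(G^{\rm ad},\mu^{\rm ad},P_0)$.*

(d) *If every non-basic central leaf has dimension $>d$, then nefness in $\mathsf R^d$ can be tested on the subvarieties lying over the basic locus.*

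Part (c) is $G$-Zip geometricity, in the sense of [CG, §1.1], for effective cones of Shimura varieties. No global relation between $X_1$ and $X_2$ is assumed. For instance, one of the two Shimura varieties may be compact and the other not.

### 1.5. Applications

For divisors, passing from the $p$-torsion to the $p$-divisible group produces no new classes. This gives:

**1.5.1. Corollary.** *The cones $\mathscr C_X$ and $\mathscr C_{G\text{-}\mathtt{Zip}^\mu}$ span the same closed cone in $\mathsf X^*(T)_{\mathbf R}$.*

We also obtain exact answers to the original question of Cooper–Goldring.

**1.5.2. Corollary.** *Suppose that every zip stratum of $X^\circ$ of codimension $<c$ is a central leaf. Then every effective class in $\mathsf T^c(X)$ is strata-effective. In particular, the conclusion holds:*

(a) *for $c\le\frac12\dim X$, if the datum is fully Hodge–Newton decomposable;*

(b) *for every $c$, if $\mathbf G$ is a spin similitude group over $\mathbf Q$ of signature $(2m,2)$, $m\ge2$;*

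(c) *for $c\le3$, if $\mathbf G$ is a unitary similitude group of any signature, attached to an imaginary quadratic field in which $p$ splits.*

Part (b) treats the pair $(\mathsf D_{m+1},\mathsf D_m)$, which is excluded from the theorem on linear stratifications in [CG, §1.6].

**1.5.3. Caution.** The closure in 1.4.2(a) is used in our proof, and we do not decide whether it can be removed. The proof also uses the lift to characteristic zero, so it does not apply to arbitrary zip period maps.

### 1.6. The method

Scholze observed that sections pulled back along the Hodge–Tate period map $\pi$ commute with prime-to-$p$ Hecke operators and can replace Hasse invariants [Sc]. We apply this idea to cycles, using the finite-level models of Pilloni–Stroh [PS].

We embed $Z$ in a horizontal cycle $\mathscr Z$. We then consider pairs of points $z$ of $\mathscr Z$ and $y$ of the second variety such that $\pi(y)$ is a general translate of $\pi(z)$ of size $p^N$. As in Kleiman's transversality theorem, this locus has the expected dimension (§4). Its image in the second variety is local.

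The automorphic line bundles at $z$ and $y$ differ by vertical divisors, whose coefficients tend to zero with $N$ (§3). An inequality of Chern–Levine–Nirenberg type, familiar from the theory of semipositive adelic metrics (cf. [CL]), turns this into convergence of intersection numbers (§5). The corollaries are proved in §6.

## 2. Notation & Background

### 2.1. Vertical divisors

From now on, cycles and Chow groups may have real coefficients. The letter $C$ denotes a variable complete, algebraically closed valued extension of $O[1/p]$, with $v(p)=1$.

Let $\mathscr V$ be a flat, projective, equidimensional $O$-scheme. A *vertical divisor* is a real combination $D$ of Cartier divisors supported on $\mathscr V_k$. For $y\in\mathscr V(C)=\mathscr V(O_C)$, let $v_D(y)$ be the valuation at $y$ of a local equation of $D$, extended linearly in $D$. This defines a continuous function on the Berkovich space of the generic fiber. If $\mathscr V$ is normal, each component $V$ of $\mathscr V_k$ gives a point $y_V$, for a suitable $C$, with
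$$v_D(y_V)=\operatorname{ord}_V(D)/\operatorname{ord}_V(p).$$
By [Fu, Th. 2.4, §20.1], vertical divisors satisfy
$$c_1(D)\cap[D']=c_1(D')\cap[D],\qquad c_1(D)\cap[\mathscr V_k]=0\qquad\text{in }\mathsf{CH}_*(\mathscr V_k).\tag{2.1.1}$$
The second identity is the case $D'=\operatorname{div}p$ of the first.

### 2.2. Integral models

Choose a symplectic embedding which gives a closed immersion $\mathcal G\subset\mathsf{GSp}(\Lambda)$, with $\Lambda$ a self-dual $\mathbf Z_p$-lattice. Lift $\mu,T,B,L,P$ to $O$. Write $\Lambda_O=\Omega_0\oplus\Lambda_1$ for the weight decomposition of $\mu$, with $\Omega_0$ stable under $P$.

The dual of $A$ extends to a semi-abelian scheme $\mathscr A$ over $\mathscr X$. Its sheaf $\Omega$ of invariant differentials is the automorphic bundle attached to $\Omega_0$ [MP, §4]. Over a henselian local ring, the finite parts of the $\mathscr A[p^m]$ form a $p$-divisible group, denoted $H$. We use two known descriptions of completed local rings.

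**2.2.1. The interior** ([Ki10, §§1.5, 2.3], [Ki17, §§1.1, 1.3]). An isomorphism at $p$ between $x$ and $x'$ induces an $O$-isomorphism $\widehat{\mathcal O}_{\mathscr X,x}\cong\widehat{\mathcal O}_{\mathscr X,x'}$. It identifies the universal $p$-divisible groups, their de Rham tensors, and their étale tensors after inverting $p$.

**2.2.2. The boundary** ([MP, Th. 4.1.5]). Along a boundary stratum, $\mathscr X$ is formally a torus embedding over a base on which the Raynaud extension is defined. Thus, at a closed boundary point,
$$\widehat{\mathcal O}_{\mathscr X,x}=R_0[[t_1,\dots,t_s]],$$
the boundary is contained in $\{t_1\cdots t_s=0\}$, and $H$ descends to $R_0$.

### 2.3. Two flag schemes

Choose a cocharacter of $T$ which defines $B\cap L$ in $L$ and separates the weights of $\Omega_0$. It gives a flag in $\Omega_0$ whose graded pieces are the weight spaces. Let $\chi_1,\dots,\chi_r$ be their determinants. Since $\Lambda$ is faithful and symplectic, the $\chi_i$ and the similitude character $\chi_0$ span $\mathsf X^*(T)_{\mathbf Q}$.

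The integral flag space $\mathscr Y\to\mathscr X$ is then a closed subscheme of the scheme of flags of this type in $\Omega$. Its automorphic line bundles satisfy $\mathscr L(\chi_i)=\det\operatorname{gr}^i\Omega$ for $i\ge1$.

Now view $\Omega_0$ as a flagged *quotient* of $\Lambda_O$. Its $\mathcal G$-orbit $\mathscr F$ is closed in the scheme of flagged quotients of $\Lambda_O$. The stabilizer is a Borel subgroup, so $\mathscr F$ is the full flag scheme of $\mathcal G^{\rm ad}_O$, of relative dimension $n:=\dim Y$. Let $\mathscr M(\lambda)$ be its homogeneous line bundles, normalized so that $\mathscr M(\chi_i)$ is the determinant of the $i$th graded piece. Both $\mathscr L(\chi_0)$ and $\mathscr M(\chi_0)$ are trivial.

### 2.4. The Hodge–Tate map

Let $\mathscr X_m$ be the normalization of $\mathscr X$ in the $\mathcal G(\mathbf Z/p^m)$-cover of the generic fiber of $\mathscr X^\circ$. Put $\mathscr X_\infty=\varprojlim\mathscr X_m$ and $\mathscr Y_\infty=\mathscr Y\times_{\mathscr X}\mathscr X_\infty$.

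By normality, the Weil pairing with an element of $\Lambda/p^m$ extends to a character of $\mathscr A[p^m]$ over $\mathscr X_m$. Pulling back $dt/t$ gives
$$\alpha_m:\Lambda\to\Omega/p^m\Omega$$
[PS, §1]. For $x\in\mathscr X_\infty(C)$, the limit $\alpha_x:\Lambda\to\Omega_x$ is the composite of a surjection $\Lambda\to T_p(H_x^D)$ with the Hodge–Tate map of the Cartier dual $H_x^D$. Here $\Omega_x$ is a free $O_C$-module.

**2.4.1. Fargues' bound** ([Fa], see also [PS, §1]). One has $p\,\Omega_x\subset O_C\,\alpha_x(\Lambda)$.

**2.4.2. Compatibility with tensors** ([CS, Th. 2.1.3, §2.3]). Suppose that $x$ lies in the generic fiber of the open Shimura variety. Then the Hodge–Tate filtration has type $\mu$ for $\mathcal G$, and its graded pieces identify the étale and de Rham $L$-torsors. Hence a flag in $\Omega_x[1/p]$ is a point of $\mathscr Y$ if and only if, together with $\alpha_x$, it is a point of $\mathscr F$.

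## 3. The period map modulo powers of $p$

### 3.1. Models at finite level

The following is a variant for flag spaces of the construction in [PS].

**3.1.1. Proposition.** *For $m\ge2$ there is a normal, flat, projective $O$-scheme $\mathscr Y_m$ over $\mathscr Y\times_{\mathscr X}\mathscr X_m$, with the same generic fiber. It carries vertical Cartier divisors $D_{m,1},\dots,D_{m,r}$ and a morphism $\pi_m:\mathscr Y_m\otimes O/p^{m-1}\to\mathscr F$, such that:*

(a) *On the special fiber, $\mathscr L(\chi_i)\cong\pi_m^*\mathscr M(\chi_i)\otimes\mathcal O(D_{m,i})$.*

(b) *For $y\in\mathscr Y_\infty(C)$, the map $\alpha_y$ and the flag $y$ define a point $\pi(y)\in\mathscr F(O_C)$, which reduces to $\pi_m(y)$.*

(c) *The number $v_{D_{m,i}}(y)$ is the relative valuation of the two lattices in $\det\operatorname{gr}^i\Omega_y[1/p]$ induced by $O_C\,\alpha_y(\Lambda)$ and by $\Omega_y$.*

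(d) *The isomorphisms of 2.2.1 identify the base changes of $(\mathscr Y_m,\pi_m)$.*

**3.1.2. Proof.** On $\mathscr X_m$, let $\Omega'\subset\Omega$ be generated by $p^m\Omega$ and by local lifts of $\alpha_m(\Lambda)$. Blow up the zeroth Fitting ideal of $\Omega/\Omega'$. The image of $\Omega'$ in $\Omega$ becomes a vector bundle $\Omega^{\rm mod}$, equal to $\Omega$ on the generic fiber.

On the generic fiber, the universal flag in $\Omega$ is therefore also a flag in $\Omega^{\rm mod}$. Let $\mathscr Y_m$ be the normalized closure of its graph in $\mathscr Y\times_{\mathscr X}\operatorname{Flag}(\Omega^{\rm mod})$. Let $D_{m,i}$ be the divisor of the map $\det\operatorname{gr}^i\Omega^{\rm mod}\to\det\operatorname{gr}^i\Omega$.

By 2.4.1, $\Omega^{\rm mod}_y=O_C\,\alpha_y(\Lambda)\supset p\,\Omega_y$ for every $y$. This gives (c). Since $\mathscr Y_m$ is normal, testing at the points $y_V$ of §2.1 gives $p\,\Omega\subset\Omega^{\rm mod}$. So $\alpha_m$ induces a surjection
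$$\Lambda\otimes\mathcal O_{\mathscr Y_m}\longrightarrow\Omega^{\rm mod}/p^{m-1}\Omega^{\rm mod}.$$
Together with the flag, it defines a morphism $\pi_m$ to the scheme of flagged quotients.

The equations of $\mathscr F$ pull back to zero modulo $p^{m-1}$. Indeed, by normality this can be tested at the $y_V$, and there it follows from 2.4.2. So $\pi_m$ factors through $\mathscr F$. Part (a) holds by construction, and (b) follows by letting $m$ grow.

Finally, $\operatorname{Spec}\widehat{\mathcal O}_{\mathscr X,x}\to\mathscr X$ is a regular morphism. Base change along it commutes with blow-ups, closures and normalizations. All the inputs are preserved in 2.2.1, which proves (d). ∎

### 3.2. The integral structure depends only on the period

**3.2.1. Proposition.** *Let $\lambda\in\mathsf X^*(T^{\rm ad})$. There are vertical divisors $D_m(\lambda)$ on $\mathscr Y_m$, and a function $\Phi_\lambda:\mathscr F(C)\to\mathbf R$ depending only on $(\mathcal G^{\rm ad},\mu^{\rm ad},\lambda)$, such that*
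$$c_1\mathscr L(\lambda)=\pi_m^*c_1\mathscr M(\lambda)+c_1(D_m(\lambda))\ \text{ on }\mathscr Y_{m,k},\qquad v_{D_m(\lambda)}(y)=\Phi_\lambda(\pi(y)).$$

**3.2.2. Proof.** Let $\varpi$ generate the kernel of $A_{\rm inf}\to O_C$, and let $u\in\mathscr F(C)$. As $\mu$ is minuscule, the parabolic underlying $u$ determines a modification $\Xi$ of type $\mu$ of the trivial $\mathcal G$-torsor over $B_{\rm dR}^+$ [SW, Prop. 19.4.2].

Apply Fargues' equivalence [SW, Th. 14.1.1] to the pairs $(V,\Xi(V))$, where $V$ runs over the $\mathbf Z_p$-representations of $\mathcal G$. The resulting Breuil–Kisin–Fargues modules form a $\mathcal G$-torsor on the punctured spectrum of $A_{\rm inf}$. It extends to $A_{\rm inf}$ by [Ans, Th. 1.1]. Its de Rham specialization is a $\mathcal G$-torsor $\mathcal E_u$ over $O_C$ with generic fiber $\Xi/\varpi\Xi$.

The two $B_{\rm dR}^+$-lattices filter each other's reductions. Multiplication by powers of $\varpi$ identifies the associated graded objects, which are $L$-torsors over $C$. So $u$ refines the filtration of $\Xi/\varpi\Xi$ to a $B$-reduction. By properness, this reduction extends to $\mathcal E_u$.

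For each $\chi\in\mathsf X^*(T)$ we obtain a lattice in the line $\mathscr M(\chi)_u[1/p]$. Let $\Phi_\chi(u)$ be the valuation of $\mathscr M(\chi)_u$ relative to this lattice. It is additive in $\chi$, and compatible with extension of $C$ and with homomorphisms of groups. Hence $\Phi_{\chi_0}$ is a constant, and $\Phi_\lambda$ depends only on the adjoint datum.

Now take $u=\pi(y)$. In the Scholze–Weinstein classification, the pair $(\Lambda,\ker(\alpha_y\otimes C))$ corresponds to a $p$-divisible group $H'=H_y^D\times\mu_{p^\infty}^{\,s}$, where $s$ is the rank of the kernel of $\Lambda\to T_p(H_y^D)$. By [SW, Lecture 14], $\mathcal E_u(\Lambda)$ is the Lie algebra of the universal vector extension of $H'$. The natural map from $\Lambda$ to it is the Hodge–Tate map into the summand $\omega_{H'^D}=\Omega_y$. By 3.1.1(c),
$$\Phi_{\chi_i}(\pi(y))=v_{D_{m,i}}(y)\qquad(i\ge1).$$

Write $\lambda=\sum_{i\ge0}a_i\chi_i$ and put $D_m(\lambda)=\sum_{i\ge1}a_iD_{m,i}+a_0\Phi_{\chi_0}\operatorname{div}p$. The second formula follows by additivity and the first from 3.1.1(a). ∎

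### 3.3. Uniform continuity

Let $X_1,X_2$ be as in 1.4.1. The isomorphism of adjoint groups lifts to $\mathbf Z_p$. So the two varieties share $\mathscr F$, $\mathscr M(\lambda)$ and $\Phi_\lambda$. We mark their other objects with superscripts.

**3.3.1. Lemma.** *For $\lambda\in\mathsf X^*(T^{\rm ad})$, there is a sequence $\varepsilon_N\to0$ such that, for all $C$ and all $y_i\in\mathscr Y^i_\infty(C)$,*
$$\pi(y_1)\equiv\pi(y_2)\bmod p^N\quad\Longrightarrow\quad|\Phi_\lambda(\pi(y_1))-\Phi_\lambda(\pi(y_2))|\le\varepsilon_N.$$

**3.3.2. Proof.** The inverse limit of the Berkovich generic fibers of the $\mathscr Y^1_m\times\mathscr Y^2_m$ is a compact Hausdorff space. By 3.2.1, the absolute value in the statement is a continuous function on it.

The congruence is a condition on the valuations of finitely many local functions at level $N+1$. It therefore defines a closed subset $K_N$. The $K_N$ decrease, and the function vanishes on their intersection, where $\pi(y_1)=\pi(y_2)$. By compactness, its supremum on $K_N$ tends to $0$. ∎

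### 3.4. Leaving the boundary

The *center* of an $O_C$-point is the image of its closed point.

**3.4.1. Lemma.** *Let $y$ be a point of $\mathscr Y_\infty$ over an algebraic closure of $O[1/p]$. There is a point $y'\in\mathscr Y_\infty(C)$, for some $C$, such that $\pi(y')=\pi(y)$, and such that the center of $y'$ in $Y$ lies over $X^\circ$ and specializes to the center of $y$.*

**3.4.2. Proof.** We may assume that $y$ is centered over the boundary. Its image $x$ in $\mathscr X$ is defined over a finite extension $O'$ of $O$. With the notation of 2.2.2, map $R_0[[t_1,\dots,t_s]]$ to $R=O'[[t]]$ by $x$ on $R_0$ and by $t_i\mapsto t_i(x)+t$. Over $R$ the group $H$ is constant, and so is $\Omega$. The generic point of the special fiber of $\operatorname{Spec}R$ maps to $X^\circ$.

Let $\overline R$ be an absolute integral closure of $R$, and $\overline O\subset\overline R$ the integral closure of $O$. Extend $t\mapsto0$ to a retraction $\overline R\to\overline O$. Since $\mathscr X_\infty\to\mathscr X$ is integral and surjective, $\operatorname{Spec}\overline R\to\mathscr X$ lifts to $\mathscr X_\infty$. The group $\mathcal G(\mathbf Z_p)$ acts transitively on the geometric fibers. So we may assume that the retraction recovers the image of $y$.

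As $H^D[p^m]$ comes from a finite $O'$-scheme, all its $\overline R$-points are defined over $\overline O$. Thus every $\alpha_m$ is constant over $\overline R$.

Extend the Gauss valuation of $R$ to $\overline R$, and let $C$ be the completed fraction field. The constant extension of the flag $y$, together with $\alpha$, gives the point $\pi(y)\in\mathscr F(C)$. By 2.4.2 this flag is a point $y'\in\mathscr Y_\infty(C)$. The centers of $y'$ and $y$ are the images of the generic and closed points of the special fiber under one morphism $\operatorname{Spec}R\to\operatorname{Flag}(\Omega)$, once $O'$ is large enough to define the flag. This gives the specialization. ∎

## 4. Intersection with a displaced diagonal

This section does not involve Shimura varieties. Write $F=\mathscr F_k$, and let $\Delta$ denote the diagonal. We use only that $\mathscr F$ is smooth and projective of relative dimension $n$, and that the tangent bundle $T_F$ is globally generated.

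### 4.1. Construction

Let $\mathscr V$ be a reduced, flat, projective $O$-scheme of pure relative dimension $d+n$. Let $N\ge1$, and suppose given a morphism
$$f=(f_1,f_2):\mathscr V\otimes O/p^{N+1}\longrightarrow\mathscr F\times\mathscr F.$$
Let $I\subset\mathcal O_{\mathscr V}$ be generated by $p^N$ and by lifts of the pulled-back equations of $\Delta$. Let $b:\mathscr W\to\mathscr V$ be the normalized blow-up of $I$, with exceptional divisor $E$. Since $p^N\in I$,
$$N\operatorname{div}p=E+E'$$
for an effective Cartier divisor $E'$. Put $\mathcal N=f_1^*T_F$ on $\mathscr W_k$.

As $p^{N+1}\in pI$, an equation of $\Delta$ gives a well-defined section of $I/pI$. These sections and $p^N$ generate $I/pI$. On $E_k$ they define a surjection $\mathcal N^\vee\oplus\mathcal O\to\mathcal O(-E)$. Dualizing gives an exact sequence of vector bundles on $E_k$:
$$0\to\mathcal O(E)\to\mathcal N\oplus\mathcal O\to\mathcal Q\to0.\tag{4.1.1}$$

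The component $\mathcal O(E)\to\mathcal O$ vanishes exactly on $E'$. The open subscheme $U=\mathscr W_k\setminus E'$ is contained in $E_k$. Over $U$, the line $\mathcal O(E)$ is spanned by $(s,1)$ for a section $s$ of $\mathcal N$.

For $\xi\in H^0(F,T_F)$, let $\Theta$ be the zero scheme of the section $(\xi,1)$ of $\mathcal Q$. It is projective and disjoint from $E'$, and it equals $\{s=\xi\}\subset U$. By global generation, the equation $s=\xi$ has codimension $n$ in $U\times H^0(F,T_F)$. Fix a general $\xi$, so that $\dim\Theta\le d$.

For a component $V$ of $\mathscr W_k$, let $\theta(V)$ be the intersection cycle of the sections $s$ and $\xi$ over $V\cap U$. It is an effective $d$-cycle on $\Theta$ [Fu, Props. 7.1, 14.1], and it is zero if $V\subset E'$. For a vertical divisor $D$ on $\mathscr W$, put
$$\theta(D)=\sum_V\operatorname{ord}_V(D)\,\theta(V).$$

### 4.2. Properties

**4.2.1. Proposition.**

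(a) *If $\theta(V)\ne0$, then $f_1(y_V)\equiv f_2(y_V)\bmod p^N$.*

(b) *Whether a point $w\in\mathscr W(O_C)$ is centered in $\Theta$ depends only on $f(w)\in(\mathscr F\times\mathscr F)(O_C/p^{N+1})$.*

(c) *One has $c_1(D)\cap\theta(D')=c_1(D')\cap\theta(D)$ in $\mathsf{CH}_{d-1}(\Theta)$.*

(d) *One has $b_*\theta(\operatorname{div}p)=f^*[\Delta]\cap[\mathscr V_k]$ in $\mathsf{CH}_d(\mathscr V_k)$.*

**4.2.2. Proof.** The center of $w$ lies in $U$ exactly when $t(f(w))$ is divisible by $p^N$ for all local equations $t$ of $\Delta$. In that case the value of $s$ is given by the residues of the $t(f(w))/p^N$. This proves (a) and (b).

Restriction to $U$, followed by the localized top Chern class of $s-\xi$, is a homomorphism $\mathsf{CH}_*(\mathscr W_k)\to\mathsf{CH}_{*-n}(\Theta)$. It commutes with Chern classes and sends $[D]$ to $\theta(D)$. So (c) follows from (2.1.1).

For (d), we work in $\mathsf{CH}_*(\mathscr W_k)$. Put $\delta=f^*[\Delta]$ and $e=c_1(E)=-c_1(E')$. Let $g_j$ be the degree $j$ part of $c(\mathcal N)/(1+e)$, so that $g_n=c_n(\mathcal N)-e\,g_{n-1}$.

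If $V\subset E$, then $f$ maps $V$ into $\Delta$. Using (4.1.1),
$$\theta(V)=g_n\cap[V],\qquad\delta\cap[V]=c_n(\mathcal N)\cap[V].$$

If $V\subset E'$, we claim that $\delta\cap[V]=e\,g_{n-1}\cap[V]$. When also $V\subset E$, this follows from the last display, because $\theta(V)=0$. Otherwise the scheme-theoretic preimage of $\Delta$ in $V$ is the Cartier divisor $E\cap V$, and the claim is [Fu, Prop. 6.1(a)].

By (2.1.1), $e\cap[E']=-e\cap[E]$. Since $\theta(E')=0$, we get
$$N\,\delta\cap[\mathscr W_k]=c_n(\mathcal N)\cap[E]+e\,g_{n-1}\cap[E']=g_n\cap[E]=\theta(E)=N\,\theta(\operatorname{div}p).$$
Finally $b_*[\mathscr W_k]=[\mathscr V_k]$, because $b$ is birational. ∎

## 5. Proof of the cone theorem

### 5.1. The cycles $Z_N$

**5.1.1. Reductions.** We may assume that $Z$ is integral. It is the image of a subvariety of $Y_1$ of the same dimension. Pushforward along $Y_2\to X_2^{P_0}$ preserves effective local cycles. By the projection formula, we may therefore assume that $P_0=B$. Then $\mathsf R^*$ is generated by the $c_1\mathscr L(\lambda)$ with $\lambda\in\mathsf X^*(T^{\rm ad})$.

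**5.1.2. A horizontal cycle through $Z$.** The cycle $Z$ need not lift to characteristic zero, so we realize it as a vertical divisor.

Complete $p$ to a regular system of parameters of $\mathcal O_{\mathscr Y^1,Z}$. The other parameters generate a prime ideal. It defines an integral closed subscheme of $\mathscr Y^1$ which contains $Z$ and is flat of relative dimension $d$ over $O$. Let $\mathscr Z$ be the normalized blow-up of this subscheme along $Z$, and let $\Psi$ be the exceptional divisor.

Then $\Psi$ is an effective vertical Cartier divisor which maps onto $Z$. So $[\Psi]$ pushes forward to $a[Z]$ for an integer $a>0$. The pair $(\mathscr Z,\Psi)$ and the projective scheme $S=\mathscr Z_k\times Y_2$ are fixed from now on.

**5.1.3. The correspondence.** Given $N$, put $m=N+2$. Let $\mathscr Z_m$ be the normalization of a component of $\mathscr Z\times_{\mathscr Y^1}\mathscr Y^1_m$ which dominates $\mathscr Z$. Let $q_1$ and $q_2$ be the generic degrees of $\mathscr Z_m\to\mathscr Z$ and $\mathscr Y^2_m\to\mathscr Y^2$. Apply §4 to
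$$\mathscr V=\mathscr Z_m\times_O\mathscr Y^2_m,\qquad f=(\pi^1_m,\pi^2_m).$$
Let $\rho=(\rho_1,\rho_2):\mathscr W_k\to S$ be the projection. We omit pullbacks of divisors and Chern classes from the notation.

The diagonal of the flag variety $F$ has a Künneth decomposition
$$[\Delta]=\sum_j\sigma_j(\mathscr M)\times\sigma'_j(\mathscr M),$$
where $\sigma_j,\sigma'_j$ are homogeneous polynomials in the $c_1\mathscr M(\lambda)$. We arrange that $\sigma_0=1$, that $\sigma_0'(\mathscr M)$ is the class of a point, and that the other $\sigma_j$ have positive degree. Write $\sigma_j(\mathscr L)$, $\sigma'_j(\mathscr L)$ for the same polynomials in the $c_1\mathscr L(\lambda)$. Put
$$\kappa=\deg\big(\sigma_0'(\mathscr L)\cap[Y_2]\big),\qquad\Gamma=\sum_j\big(\sigma_j(\mathscr L)\cap[\mathscr Z_k]\big)\times\big(\sigma_j'(\mathscr L)\cap[Y_2]\big)\in\mathsf{CH}_d(S).$$
Neither depends on $N$.

**5.1.4. Lemma.** *One has $\kappa>0$, and*
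$$\rho_*\theta(\operatorname{div}p)=q_1q_2\,\Gamma,\qquad\rho_{1*}\theta(\Psi)=q_1q_2\,\kappa\,[\Psi].$$

**5.1.5. Proof.** By 3.2.1, $\pi_m^*c_1\mathscr M(\lambda)$ and $c_1\mathscr L(\lambda)$ differ by a vertical divisor. By (2.1.1), they are interchangeable in any polynomial that is capped with the class of a whole special fiber. With 4.2.1(d), this gives the first formula.

For the same reason, $q_2\kappa$ is the degree of $\pi_m^2:\mathscr Y^2_{m,k}\to F$. So $\kappa\ge0$. If $\kappa$ were zero, every tautological class of top degree on $Y_2$ would have degree zero, contradicting §1.1.

Pushing the first formula to $\mathscr Z_k$ kills the terms with $j\ne0$, for dimension reasons. Hence
$$\rho_{1*}\theta(\operatorname{div}p)=q_1q_2\kappa\,[\mathscr Z_k].$$
This is an equality of cycles, since $\dim\mathscr Z_k=d$.

If a component $V_0$ of $\mathscr Z_k$ occurs in $\rho_{1*}\theta(V)$, then $V$ maps onto $V_0$. As $\mathscr Z$ is normal,
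$$\operatorname{ord}_V(\Psi)/\operatorname{ord}_V(p)=\operatorname{ord}_{V_0}(\Psi)/\operatorname{ord}_{V_0}(p).$$
Comparing the coefficients of each $V_0$ gives the second formula. ∎

We define the effective $d$-cycle with rational coefficients
$$Z_N=\frac{1}{q_1q_2\,\kappa\,a}\ \rho_{2*}\theta(\Psi)\quad\text{on }Y_2.\tag{5.1.6}$$
Theorem 1.4.1 follows from the next two propositions.

### 5.2. Locality

**5.2.1. Proposition.** *The cycle $Z_N$ is local.*

**5.2.2. Proof.** The second variety enters the construction only through $\mathscr Y_m^2\to\mathscr Y^2$ and $\pi^2_m$. The data $\mathscr Z_m$, $\Psi$ and $\xi$ are the same over all points of $X_2$.

Normalized blow-ups, intersection multiplicities and proper pushforward commute with the regular base change $\operatorname{Spec}\widehat{\mathcal O}_{\mathscr X^2,x}\to\mathscr X^2$. By 3.1.1(d), every isomorphism at $p$ therefore preserves $Z_N$.

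It remains to exclude components over the boundary. As $\dim\rho_2(\Theta)\le d$, each component of $Z_N$ is a component of $\rho_2(\Theta)$. So it suffices to show that the part of $\rho_2(\Theta)$ over $X_2^\circ$ is dense.

By flatness, a closed point of $\Theta$ is the center of a point $(z,y)$ of the generic fiber of $\mathscr V$, defined over a finite extension of $O[1/p]$. Lift $y$ to infinite level and choose $y'$ as in 3.4.1. Then $f(z,y')=f(z,y)$, so $(z,y')$ is centered in $\Theta$ by 4.2.1(b). Thus the center of $y'$ lies in $\rho_2(\Theta)$. It lies over $X_2^\circ$ and specializes to the center of $y$, as required. ∎

### 5.3. Convergence

**5.3.1. Proposition.** *The projections $\tau(Z_N)$ converge to $\tau(Z)$.*

**5.3.2. Proof.** It suffices to evaluate on a monomial $c=\prod_{j=1}^dc_1\mathscr L(\lambda_j)$ with $\lambda_j\in\mathsf X^*(T^{\rm ad})$. Let $l_j$ and $l'_j$ be the pullbacks to $S$ of $c_1\mathscr L(\lambda_j)$ from $Y_1$ and $Y_2$. By 5.1.4 and (5.1.6),
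$$q_1q_2\kappa a\,\big(\tau(Z)-\tau(Z_N)\big)(c)=\deg\big((l_1\cdots l_d-l'_1\cdots l'_d)\cap\theta(\Psi)\big).\tag{5.3.3}$$

Put $D_j=D^1_m(\lambda_j)-D^2_m(\lambda_j)$ on $\mathscr W$. On $\Theta$ we have $f_1=f_2$, so $l_j-l'_j=c_1(D_j)$ there by 3.2.1. By 4.2.1(c),
$$(l_j-l'_j)\cap\theta(\Psi)=c_1(\Psi)\cap\theta(D_j).$$
Telescoping, the right side of (5.3.3) equals
$$\sum_{j=1}^d\deg\big(l_1\cdots l_{j-1}\;c_1(\Psi)\;l'_{j+1}\cdots l'_d\cap\rho_*\theta(D_j)\big).\tag{5.3.4}$$
All the Chern classes in (5.3.4) live on $S$ and are independent of $N$.

Choose an ample class $h$ on $S$ such that all of $h\pm l_j$, $h\pm l_j'$ and $h\pm c_1(\Psi)$ are ample. Write each factor $u$ in (5.3.4) as $\frac12(h+u)-\frac12(h-u)$ and expand. On any $d$-dimensional subvariety of $S$, the degree of each product in (5.3.4) is then at most the degree of $h^d$ in absolute value.

Take $\varepsilon_N$ as in 3.3.1, valid for all the $\lambda_j$. By 4.2.1(a) and 3.2.1,
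$$|\operatorname{ord}_V(D_j)|\le\varepsilon_N\operatorname{ord}_V(p)\qquad\text{whenever }\theta(V)\ne0.$$
The $\theta(V)$ are effective. So each coefficient of $\rho_*\theta(D_j)$ is, in absolute value, at most $\varepsilon_N$ times the corresponding coefficient of $\rho_*\theta(\operatorname{div}p)$.

By 5.1.4, the absolute value of (5.3.4) is therefore at most $d\,\varepsilon_N\,q_1q_2\deg(h^d\cap\Gamma)$. The degrees $q_1q_2$ cancel in (5.3.3), and we obtain
$$\big|(\tau(Z)-\tau(Z_N))(c)\big|\le\frac{d\,\deg(h^d\cap\Gamma)}{\kappa\,a}\,\varepsilon_N\longrightarrow0.$$
This proves 5.3.1, and with it Theorem 1.4.1. ∎

## 6. Cones, divisors & strata-effectivity

### 6.1. Proof of 1.4.2

Taking $X_1=X_2$ in 1.4.1 gives the equality of closures, and (b) is its dual. A convex cone and its closure have the same interior. A rational point of a cone spanned by rational vectors is a non-negative rational combination of them. This completes (a).

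For (c), apply 1.4.1 in both directions. For (d), the support of a local $d$-cycle has image in $X^\circ$ of dimension at most $d$. This image is a union of central leaves, so it meets no non-basic leaf. Now apply (b). ∎

### 6.2. Components of strata

**6.2.1. Lemma.** *Let $Z$ be an irreducible component of a flag stratum closure $\overline Y_w$, or of a zip stratum closure $\overline X_w$. Then $\tau(Z)$ is a non-negative multiple of the projection of the whole closure.*

**6.2.2. Proof.** The scheme $\overline Y_w$ is smooth over a Schubert stratum closure, hence normal. So a component $Z$ is open and closed in it.

On each flag stratum closure, a power of any automorphic line bundle has a rational section whose divisor is given by Chevalley's formula [CG, §§2.7–2.8]. This divisor is a combination of smaller strata closures, with coefficients depending only on the zip datum. Restrict these sections to $Z$ and iterate. This gives
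$$\tau(Z)=\#(Z\cap Y_e)\cdot a_w,$$
where $Y_e$ is the zero-dimensional stratum and the functional $a_w$ is independent of $Z$. Summing over the components proves the claim for $Y$.

For $w\in{}^IW$, the map $Y_w\to X_w$ is finite and surjective [GK19, §2]. The claim for $X$ follows by pushforward. ∎

### 6.3. Proof of 1.5.1

Put $\mathcal Y=G\text{-}\mathtt{ZipFlag}^\mu$, and let $\zeta_Y:Y\to\mathcal Y$ be the base change of $\zeta$. We first show that every effective local divisor $D$ on $Y$ has the same projection as the pullback of an effective $\mathbf Q$-divisor on $\mathcal Y$.

The open zip stratum $U\subset X^\circ$ is the $\mu$-ordinary locus, and it is a single central leaf [SZ, Th. D]. Let $L_1$ be the intersection of the Galois conjugates of $L$. The group $L_1(\mathbf Z_p)$ acts on the $\mu$-ordinary $p$-divisible group with tensors. It surjects onto $L_1(\mathbf F_p)$, which is the group of automorphisms of the $\mu$-ordinary $G$-zip over $k$ [KW, §3.2].

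Hence any two $k$-points of $Y|_U$ with isomorphic images in $\mathcal Y$ are related by an isomorphism at $p$. So $D$ has the same multiplicity at both. Smooth pullback preserves multiplicities, so the two pullbacks of $D$ to $Y|_U\times_{\mathcal Y}Y|_U$ agree. Thus $D|_U$ descends to the stack.

Let $\mathcal D$ be the closure in $\mathcal Y$ of the descended divisor. Every component of $\zeta_Y^*\mathcal D$ dominates a component of $X$. As $D$ has no component over the boundary, $D-\zeta_Y^*\mathcal D$ is effective and lies over the zip strata of codimension one. Its components are components of flag strata closures. So 6.2.1 proves the assertion.

Now let $\lambda\in\mathscr C_X$. A power of $\mathscr L(\lambda)$ has a non-zero section on some connected component $Y^+$ of $Y$. We have $\tau(Y^+)\neq0$, since the Hodge line bundle is nef and big on each component of $X$ and some automorphic line bundle is ample on the fibers of $Y\to X$. By 6.2.1 with $w=w_0$, the projection of the divisor of this section on $Y^+$ is a positive multiple of $\tau(c_1\mathscr L(\lambda)\cap[Y])$.

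By 1.4.1 and the assertion above, $c_1\mathscr L(\lambda)$ is a limit of classes of effective $\mathbf Q$-divisors on $\mathcal Y$. Each such class is the Chern class of a positive rational multiple of an element of $\mathscr C_{G\text{-}\mathtt{Zip}^\mu}$. The kernel of $\mathsf X^*(T)_{\mathbf Q}\to\mathsf R^1$ is spanned by $\mathsf X^*(G)$, which is contained in $\mathscr C_{G\text{-}\mathtt{Zip}^\mu}$. So $\lambda$ lies in the closed cone spanned by $\mathscr C_{G\text{-}\mathtt{Zip}^\mu}$. The reverse inclusion is pullback along $\zeta$. ∎

### 6.4. Proof of 1.5.2

Let $Z$ be an effective local cycle of codimension $c$ on $X$. Its support in $X^\circ$ is a union of leaves, so it misses every stratum of codimension $<c$. Each component of $Z$ meets $X^\circ$, and is therefore a component of a stratum closure of codimension $c$.

By 6.2.1, $\tau(Z)$ lies in the cone spanned by the $\tau(\overline X_w)$ of codimension $c$. This cone is finitely generated, hence closed. By 1.4.1 it contains the projection of every effective cycle of codimension $c$. The classes of strata closures form a basis of $\mathsf T^c(X)$, on which $\tau$ is injective. This proves the general statement.

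(a) In the fully Hodge–Newton decomposable case, every zip stratum is either contained in the basic locus or is a central leaf [SZ, Th. D]. The basic locus has dimension at most $\frac12\dim X$ [SZ, Th. A]. So the hypothesis holds.

(b) These data are fully Hodge–Newton decomposable ([GHN], [SZ, §7]), so (a) covers $c=m$. In every other degree $\mathsf T^c(X)$ is spanned by one stratum closure. The coefficient of an effective class is then non-negative, as one sees by intersecting with a power of an ample class.

(c) Let $(a,b)$ be the signature. The leaves are classified by $p$-divisible groups of height $a+b$ and dimension $a$. Consider the ordinary group, and the products of an ordinary group with the simple minimal group of slope $\frac12$, $\frac13$ or $\frac23$, as far as the signature allows them.

These groups are minimal, so each of their leaves is a zip stratum [Oo]. By the dimension formula for leaves [SZ, Th. C], their codimensions are $0,1,2,2$. The strata of codimension $j$ are counted by the partitions of $j$ in an $a\times b$ box. So these are all the strata of codimension $\le2$, and the hypothesis holds for $c\le3$. ∎
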